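# Output-sensitive convex hulls and Delaunay triangulations in every fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d$, the convex hull of $n$ points in general position in $\mathbb R^d$ with $O(\log n)$-bit coordinates can be computed deterministically in $O(n\log n+f\log^{2d}n)$ time, where $f$ is the number of faces. Bounds near-linear in $n+f$ were known only for $d\le5$. The algorithm also builds a data structure of size $O(f\log^d n)$ that answers exact membership and extreme-point queries in $O(\log n)$ time. For Delaunay triangulations we remove the restriction on precision and obtain expected time $O(f\log^2 n)$ in every fixed dimension.

## 1. Introduction

The convex hull of $n$ points in $\mathbb R^d$ can have anywhere from $O(1)$ to $\Theta(n^{\lfloor d/2\rfloor})$ faces. It is a long-standing question whether it can be computed in time close to the size of the input plus the output [19]. Throughout, $d\ge2$ is fixed and constants may depend on it.

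### Previous results

For points in general position whose hull has $f$ faces, the best bounds are as follows. The notation $\tilde O$ hides polylogarithmic factors.

| Dimension | Time | Source |
|---|---|---|
| $2,3$ | $O(n\log f)$ | Kirkpatrick–Seidel [12], Clarkson–Shor [11] |
| $4$ | $O((n+f)\log^2 f)$ | Chan–Snoeyink–Yap [9] |
| $5$ | $O((n+f)\log^3 f)$ | Amato–Ramos [3] |
| any | $\tilde O(n^{2-2/(\lfloor d/2\rfloor+1)}+f)$ | Seidel [18], Matoušek–Schwarzkopf [14] |
| any | $\tilde O(n+(nf)^{1-1/(\lfloor d/2\rfloor+1)})$ | Chan [8] |
| any | $\tilde O(n+(nf)^{1-1/\lceil d/2\rceil}+fn^{1-2/\lceil d/2\rceil})$ | Chan–Snoeyink–Yap [9] |

For $f=\Theta(n)$ the best of these is $\tilde O(n^{2-2/\lceil d/2\rceil})$. The exponent is $4/3$ in dimension six and tends to $2$. These bounds hold for real inputs. I know of no better exponent for integer inputs. For exact polytope queries with near-linear space, the best known query time is roughly $n^{1-1/\lfloor d/2\rfloor}$ [13].

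Mesh generation has given more in the special case of Delaunay triangulations. Miller, Sheehy and Velingker [17] compute a well-spaced superset and its approximate Delaunay graph in output-sensitive time. Miller and Sheehy [16] use a well-spaced superset to compute the Delaunay triangulation of the input itself in $O(f\log n\log\Delta)$ time. Here $\Delta$ is the ratio of the largest to the smallest interpoint distance.

### New results

A *flag* of a $d$-polytope is a chain of faces $G_0\subset\dots\subset G_{d-1}$ with $\dim G_i=i$. Let $F$ be the number of flags, which is also the number of $d$-simplices in the barycentric subdivision. For simplicial or simple polytopes, and so for points in general position, $F=\Theta(f)$.

In the first three statements, coordinates are rationals with $L$-bit numerators and denominators. Time and space refer to a word RAM with $O(L)$-bit words. The input points are distinct, so $\log n=O(L)$.

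**Theorem 1.** The face lattice of the convex hull of $n$ points in $\mathbb R^d$ can be computed deterministically in $O(nL+FL^{2d})$ time. General position is not required.

**Theorem 2.** In the same time one can build a data structure of size $O(FL^d)$ that answers the following $O(L)$-bit queries exactly in $O(L)$ time:

- decide whether a point lies in the hull;
- find an input point minimizing a linear function.

**Corollary 3.**

(a) The face lattice of a bounded, full-dimensional intersection of $n$ halfspaces, with $F$ flags, can be computed in $O(nL+FL^{2d})$ time.

(b) The Voronoi or power diagram of $n$ sites in general position in $\mathbb R^d$, with $f$ faces, can be computed in $O(nL+fL^{2d+2})$ time. Exact nearest-site queries then take $O(L)$ time and $O(fL^{d+1})$ space.

The last result allows arbitrary real coordinates. It uses the real RAM with the floor and logarithm operations customary for quadtrees.

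**Theorem 4.** The Delaunay triangulation of $n$ points in general position in $\mathbb R^d$, with $f$ faces, can be computed by a Las Vegas algorithm in expected time $O(f\log^2n)$.

Thus, up to polylogarithmic factors, the output-sensitive problem is settled for hulls of $O(\log n)$-bit points in general position and for Delaunay triangulations of real points in general position. I do not obtain a precision-independent bound for general hulls, or the ideal bound $O(n\log f+f)$.

### Method and credit

As in [17], we grow a well-spaced set of auxiliary points, keep only an approximate neighbor graph, and locate input points by short walks. Our set is well spaced in the intrinsic Hilbert-type geometry of the unknown hull.

Vernicos and Walsh [20] bounded the volume of Hilbert balls in a polytope by the number of flags times a polynomial in the radius. Lemma 6(a) is a discrete version of their bound. Nets in this geometry were used for *approximate* membership queries by Arya, da Fonseca and Mount [4] and by Abdelkader and Mount [1]. Our membership walk follows theirs.

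The main difficulty is to build the net without knowing the hull, since we cannot afford to show every input point to every node. Instead, each node keeps a small grid coreset, in the style of [2], and passes new entries to its neighbors. Lemma 9 shows that this local exchange gives every node an accurate picture of the entire input. That picture is enough to extend the net.

## 2. The geometry of the hull

Let $D=d+1$ and $\kappa=4^D$. Logarithms are base 2. Identify $\mathbb R^d$ with the hyperplane $e=1$ in $\mathbb R^D$, where $e$ is the first coordinate.

Let $P$ be the input, $Q=\operatorname{conv}P$, and $K=\operatorname{cone}P$. We assume $\dim Q=d$; otherwise we first drop redundant coordinates. We use repeatedly that a nonzero number obtained from $O(L)$-bit rationals by $O(1)$ arithmetic operations has absolute value between $2^{-O(L)}$ and $2^{O(L)}$.

Write $u\preceq v$ if $v-u\in K$. For $x,y\in\operatorname{int}K$ define
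$$\|v\|_x=\min\{t\ge 0:-tx\preceq v\preceq tx\}=\max_h\frac{|h(v)|}{h(x)},$$
$$\rho(x,y)=\log\max(\|x\|_y,\|y\|_x)=\max_h\left|\log\frac{h(x)}{h(y)}\right|.$$
Here $h\ge0$ ranges over the facet inequalities of $K$. The function $\rho$ is Thompson's metric, and "distance" means $\rho$ until Section 7. Two facts follow from the definitions:
$$x\preceq ty\ \Longrightarrow\ \|\cdot\|_y\le t\|\cdot\|_x, \tag{1}$$
$$g\text{ linear and nonnegative on }K\ \Longrightarrow\ |g(v)|\le g(x)\|v\|_x. \tag{2}$$
In particular, the norms at two points at distance $r$ agree within a factor $2^r$.

The following greedy choice of a basis is standard (compare [5]).

**Lemma 5.** From a finite nonempty set $V$ of nonzero vectors in $\mathbb R^D$, one can select in $O(|V|)$ time independent vectors $b_1,\dots,b_k$ such that every $v\in V$ equals $\sum\alpha_ib_i$ with $\sum|\alpha_i|\le2^D$. If $V\subset K$, their average $b$ satisfies $v\preceq\kappa b$ for all $v\in V$.

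*Proof.* Choose $b_i\in V$ farthest, in the Euclidean sense, from the span of its predecessors, until $V$ is spanned. Let $b_i^*$ be its component orthogonal to that span. Then $|\langle b_i^*,v\rangle|\le\langle b_i^*,b_i\rangle$ for all $v\in V$. Taking inner products with $b_i^*$ gives $|\alpha_i|\le1+\sum_{l>i}|\alpha_l|$, so $\sum|\alpha_i|\le2^k-1$. The last claim follows from $D2^D\le\kappa$. ∎

Apply the lemma to $P$. Let $B$ be the matrix whose columns are the selected points, and let $o$ be their average. Then
$$q\preceq\kappa o\qquad\text{for all }q\in Q. \tag{3}$$
For $j\ge0$ put $q^{(j)}=(1-2^{-j})q+2^{-j}o$ and
$$Q_j=\{q^{(j)}:q\in Q\}=\{x\in Q:2^{-j}o\preceq x\}.$$
These are nested convex sets, and $Q_0=\{o\}$. For $q\in Q$, the distance from $q^{(j)}$ to $q^{(j+1)}$ is at most $1$ if $j\ge1$, by comparing coefficients. For $j=0$ it is at most $\log\kappa=2D$, by (3).

Call a set *separated* if its pairwise distances exceed $1$.

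**Lemma 6.**

(a) For $j\ge1$, a separated subset of $Q_j$ has $O(Fj^d)$ points.

(b) For constant $r$, a separated set has $O(1)$ points within distance $r$ of any point.

*Proof.* (a) The polytope $Q$ is a union of $F$ simplices. Fix one, with vertices $v_1,\dots,v_D$, and put $\delta=2^{-j}/(4D\kappa)$. For $x=\sum\lambda_iv_i$ in this simplex and in $Q_j$, let $\tilde x=\sum(\lambda_i+\delta)v_i$. By (3), $x\preceq\tilde x\preceq\frac54x$.

Label $x$ by the integers $\lfloor\log_{3/2}(\lambda_i+\delta)\rfloor$. Each takes $O(j)$ values. Some $\lambda_i$ is at least $1/D$, so there are $O(j^d)$ labels. If $x$ and $y$ have the same label, then
$$x\preceq\tilde x\preceq\tfrac32\tilde y\preceq\tfrac{15}8y,$$
and symmetrically. Hence $\rho(x,y)<1$.

(b) Points within distance $r$ of $x$ have $\|\cdot\|_x$-norm at most $2^r$. If two of them satisfy $\rho(y,z)>1$, then $\|y-z\|_y>\frac12$, so $\|y-z\|_x>2^{-r-1}$. A volume argument in this $D$-dimensional normed space gives the bound. ∎

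## 3. Sketches and charts

A subset $S\subseteq P$ is an *$\eta$-sketch at $x$* if for every $p\in P$ there are $s\in S$ and $\mu>0$ with
$$\|p-\mu s\|_x\le\eta\|p\|_x.$$
It is then a $4^r\eta$-sketch at every point within distance $r$ of $x$.

Define $\|\cdot\|^S_x$ and $\rho_S$ as before, with $\operatorname{cone}S$ in place of $K$. Give them the value $\infty$ if a base point is not interior to $\operatorname{cone}S$. For $|S|=O(1)$ they can be evaluated in constant time. Since $\operatorname{cone}S\subseteq K$, they never underestimate the true norm and distance.

**Lemma 7.** If $S$ is a $\frac1{4D}$-sketch at $x$, then $\|\cdot\|^S_x\le2\|\cdot\|_x$. If it is also such a sketch at $y$, then $\rho_S(x,y)\le\rho(x,y)+1$.

*Proof.* Let $g$ be a linear function that is nonnegative on $S$. Let $m$ be its maximum on the unit ball of $\|\cdot\|_x$, attained at $v$. The sketch property gives $g(p)\ge-\frac m{4D}\|p\|_x$ for every $p\in P$.

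By Carathéodory's theorem, $x-v\in K$ is a sum of at most $D$ nonnegative multiples of input points. Each summand lies between $0$ and $2x$ in the order, so it has norm at most $2$. Therefore $g(x-v)\ge-m/2$, that is, $g(x)\ge m/2$.

This holds for every such $g$. Hence $x\pm w/2\in\operatorname{cone}S$ whenever $\|w\|_x\le1$, and both claims follow. ∎

A *chart at $x$* is a matrix $A_x$ such that
$$\|v\|_x\le\|A_xv\|_\infty\le\kappa\|v\|_x\qquad\text{for all }v.$$

The matrix $A_o=DB^{-1}$ is a chart at $o$. The left inequality is immediate. For the right one, every $w\in K$ satisfies $\|B^{-1}w\|_\infty\le2^De(w)$. Apply this to $w=o\pm v$, where $\|v\|_o\le1$.

A chart at $x$ can be computed in constant time from a constant-size $\frac1{4D}$-sketch $S$ at $x$. Normalize the facet functionals of $\operatorname{cone}S$ to equal $1$ at $x$, and apply Lemma 5 to them. Take $2^D$ times the selected functionals as the rows of $A_x$. Then $\|v\|^S_x\le\|A_xv\|_\infty\le2^D\|v\|^S_x$, and Lemma 7 applies.

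For a positive integer $M$, the *$M$-cell of $p$ at $x$* is the coordinatewise floor of $MA_xp/\|A_xp\|_\infty$. One coordinate equals $\pm M$, so there are $O(M^d)$ cells. If $p$ and $s$ have the same cell, then $\mu=\|A_xp\|_\infty/\|A_xs\|_\infty$ satisfies
$$\|p-\mu s\|_x\le\frac\kappa M\|p\|_x. \tag{4}$$

## 4. Building the net

### Parameters and invariants

Set
$$R=2D+11,\qquad\eta=\frac{4^{-2R}}{16\kappa}.$$
An $\eta$-sketch at $x$ is a $\frac1{16\kappa}$-sketch at every point within distance $2R$ of $x$. So Lemma 7 applies throughout that ball.

The construction has phases $0,\dots,J$, where $J=\Theta(L)$ is chosen in Section 5. Let $M$ be a sufficiently large constant multiple of $J$.

To *round* a point of $\mathbb R^d$ is to round its coordinates to multiples of $2^{-W}$. For $y\in Q_J$ we have $\|v\|_y\le2^J\|A_ov\|_\infty$. We can therefore fix $W=O(L)$ so that every rounding error has norm at most $1/16$ at every $y\in Q_J$.

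We maintain a graph whose nodes are interior points of $Q$. Each node $x$ has a chart and a table $T_x$ with one slot for each $M$-cell. The basic operation is the following.

> **Offer $p$ to $x$.** If the slot for $p$ in $T_x$ is empty, store $p$ there and offer $p$ to every neighbor of $x$. Otherwise do nothing.

After phase $j$, these invariants hold.

- **(I1)** The nodes are separated and lie in $Q_{j+2}$. Every point of $Q_j$ is within distance $3$ of a node.
- **(I2)** Distinct nodes at distance at most $R$ are adjacent. Adjacent nodes are at distance at most $R+1$.
- **(I3)** Every stored point has been offered to all neighbors of its node. Every $p\in P$ has been offered to a known node within distance $4$ of $p^{(j)}$.
- **(I4)** Every node $x$ has an $\eta$-sketch $S_x$ of size $O(1)$.

By Lemma 6(b), the graph has bounded degree.

The operation $\mathrm{Step}(x,y')$ searches $x$ and its neighbors for a node $z$ with $\rho_{S_x}(z,y')\le4$. It takes constant time. If it succeeds, then $y'$ is interior to $Q$ and $\rho(z,y')\le4$.

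**Lemma 8.** Suppose (I1) and (I2) hold for $j$ and the node $x$ has its sketch. If $\rho(x,y)\le4$, $y'\in Q_j$, and $\rho(y,y')\le2D+4$, then $\mathrm{Step}(x,y')$ succeeds.

*Proof.* Some node $z$ is within distance $3$ of $y'$, and so within distance $R$ of $x$. It is examined, and Lemma 7 gives $\rho_{S_x}(z,y')\le4$. ∎

### Local exchange is enough

An offered point may be stopped at once by an occupied slot. The occupant travels in its place, and may be stopped in turn. We must show that these substitutions do not amplify errors, although distant nodes have very different norms. The proof finds a route along which suitably scaled norms only decrease.

**Lemma 9.** If (I1)–(I3) hold for some $1\le j\le J$, then $T_x$ is an $\eta/3$-sketch at $x$, for every node $x$.

*Proof.* Write $x=q^{(j+2)}$ with $q\in Q$, and let $x'=q^{(j)}\in Q_j$. Then $\rho(x,x')\le2$. Fix $p\in P$ and put
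$$a=p^{(j)},\qquad\lambda=1/\|p\|_{x'},\qquad u=\lambda p,\qquad m=2(j+2D).$$
Applying (2) to $e$ gives $\lambda\le1$. By (3), $p\preceq\kappa2^jx'$ and $x'\preceq\kappa2^ja$. The first of these gives $\lambda\ge1/(\kappa2^j)$. Since $2^m=(\kappa2^j)^2$, we obtain
$$2^{-m}x'\preceq\lambda a\preceq u+2^{-j}o\preceq2x',\qquad u\preceq2\lambda a. \tag{5}$$

*The route.* Define $w_0=\lambda a$ and $w_i=\lambda a+2^{i-1-m}x'$ for $1\le i\le m+1$. By (5),
$$w_i\preceq w_{i+1}\preceq2w_i,\qquad x'\preceq w_{m+1}\preceq3x',\qquad\|u\|_{w_0}\le2.$$
By (1), the norms $\|\cdot\|_{w_i}$ are nonincreasing in $i$.

The points $z_i=w_i/e(w_i)$ lie on the segment from $a$ to $x'$, and hence in $Q_j$. Consecutive ones are within distance $1$, and $\rho(z_{m+1},x)\le\log3+2\le4$.

Choose nodes $y_i$ within distance $4$ of $z_i$. Take $y_0$ to be the node to which $p$ was offered in (I3), and take $y_{m+1}=x$. Consecutive nodes are within distance $9$, so they are equal or adjacent.

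*The substitutions.* Let $s_{-1}=p$. For $i=0,\dots,m+1$, let $s_i$ be the occupant of the slot for $s_{i-1}$ at $y_i$. By (I3) and induction, that slot is occupied.

Put $\theta=4^4\kappa/M$ and $u_{-1}=u$. Relative errors at $w_i$ equal relative errors at $z_i$, because the two norms are proportional. So (4) gives successive positive multiples $u_i$ of $s_i$ with
$$\|u_i-u_{i-1}\|_{w_i}\le\theta\|u_{i-1}\|_{w_i}.$$
Since the norms are nonincreasing, induction gives $\|u_{i-1}\|_{w_i}\le2(1+\theta)^i$. For the same reason, the errors can be added in the last norm:
$$\|u_{m+1}-u\|_{w_{m+1}}\le\sum_{i=0}^{m+1}2\theta(1+\theta)^i=2\big((1+\theta)^{m+2}-1\big).$$

Passing to the norm at $x'$, where $\|u\|_{x'}=1$, costs a factor $3$. Passing to relative error at $x$ costs a further factor $16$. Thus a positive multiple of $s_{m+1}\in T_x$ approximates $p$ at $x$ with relative error at most $96((1+\theta)^{m+2}-1)$. Since $m=O(J)$, this is at most $\eta/3$ when $M/J$ is a large enough constant. ∎

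To obtain $S_x$, we *thin* $T_x$ by keeping one point in each $\lceil3\kappa/\eta\rceil$-cell. This leaves $O(1)$ points. By (4), the total relative error is at most $\frac\eta3+(1+\frac\eta3)\frac\eta3\le\eta$.

### The phases

In phase $0$, create the node $o$, offer every input point to it, and thin its table. Invariant (I4) follows from (4), and the other invariants are immediate.

Phase $j\ge1$ has four steps. Nodes from earlier phases are called *old*.

**Step 1: generate candidates.** Let $r=2D+3$. For each old node $x$, consider the $O(1)$ vectors
$$w=A_x^{-1}g,\qquad g\in2^{-r-4}\mathbb Z^D,\quad\|g\|_\infty\le\kappa2^r.$$
For each one with $e(w)>0$, round $w/e(w)$ to a point $z$. Keep $z$ as a *candidate with parent $x$* if
$$\rho_{S_x}(x,z)\le r+2\qquad\text{and}\qquad\|o\|_z^{S_x}\le2^{j+2}.$$
Every candidate lies in $Q_{j+2}$ and within distance $R$ of its parent.

Every $y=q^{(j)}\in Q_j$ is within distance $1$ of a candidate. To see this, take an old node $x$ within distance $3$ of $q^{(j-1)}$, so that $\rho(x,y)\le r$. One of its vectors $w$ satisfies $\|w-y\|_x\le2^{-r-4}$, and hence $\|w-y\|_y\le\frac1{16}$. By (2), $|e(w)-1|\le\frac1{16}$. Therefore
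$$\|z-y\|_y\le\tfrac2{15}+\tfrac1{16}<\tfrac12,$$
which gives $\rho(z,y)\le1$. By Lemma 7, this $z$ passes both tests.

**Step 2: add nodes.** Process the candidates one at a time. For a candidate $z$ with parent $x$, form a list of $O(1)$ existing nodes that includes all those within distance $R$ of $z$, as explained below.

Discard $z$ if some listed node $z'$ has $\rho_{S_x}(z,z')\le2$. Otherwise make $z$ a node, compute its chart from $S_x$, and join it to every listed $z'$ with $\rho_{S_x}(z,z')\le R+1$.

Every node within distance $R$ of $z$ is within distance $2R$ of $x$, so its distance from $z$ is overestimated by at most $1$. This preserves separation and (I2). Each candidate ends within distance $2$ of a node, which establishes (I1).

It remains to form the list. Each required node is an old node within distance $3R$ of $x$, or a child of such a node added in this phase. These old nodes are reachable from $x$ by $O(1)$ edges, for the following reason.

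Any two of them are within distance $2$ of points $v,v'\in Q_{j-1}$ with $\rho(v,v')\le t$, for a constant integer $t$. Cut the segment $vv'\subset Q_{j-1}$ into $2^t$ equal pieces. Consecutive division points are within distance $1$. By the old invariants, the nodes covering them are equal or adjacent.

A graph search of constant depth, which also collects the new children of the nodes it visits, therefore produces the list in constant time.

**Step 3: exchange points.** Offer all stored points across each new edge. For each $p\in P$, use Step to move from its node near $p^{(j-1)}$ to a node near $p^{(j)}$, and offer $p$ there. Lemma 8 applies because the starting node is old. This establishes (I3).

**Step 4: thin.** Compute $S_x$ from $T_x$ for every new node, retaining the table. Lemma 9 establishes (I4).

### Cost

There are $O(FJ^d)$ nodes and edges by Lemma 6. Steps 1 and 2 take constant time per node per phase. Moving and initially offering the input points takes $O(nJ)$ time.

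Each table slot is filled at most once during the entire construction, and its occupant crosses each incident edge $O(1)$ times. All remaining work therefore takes $O(FJ^dM^d)$ time.

The numbers stay small. Every node other than $o$ is rounded, and every chart is computed from one node and $O(1)$ input points. So all numbers have $O(L)$ bits.

The total time is $O(nL+FL^{2d})$. After phase $J$ we discard the tables. The graph and sketches occupy $O(FL^d)$ words.

## 5. Exact queries: proof of Theorem 2

We choose $J$ to be an even, sufficiently large constant multiple of $L$.

### Membership

Given $q$, start at $o$ and apply Step successively to $q^{(1)},\dots,q^{(J)}$. Answer yes if every step succeeds.

If $q\in Q$, every step succeeds by Lemma 8. If $q\notin Q$, some facet functional has $h(q)\le-2^{-O(L)}$ and $h(o)\le2^{O(L)}$. Then $h(q^{(J)})<0$, so the last step cannot succeed.

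### Extreme points

Let $c$ be the query function and let $p^*\in P$ be a minimizer. For the analysis, put $h=c-c(p^*)e$. This function is nonnegative on $K$ and vanishes at $p^*$.

After $k$ iterations we have a point $y$ and a node $x$ such that
$$y\in Q_{2k},\qquad\rho(x,y)\le4,\qquad p^*\preceq4\kappa y,\qquad h(y)\le0.9^kh(o). \tag{6}$$
Initially $x=y=o$.

In an iteration, let $S=S_x$ and compute
$$V=\Big\{s\in S:\ \|s\|^S_y\le16\kappa,\quad c(s)\le\tfrac12\big(c(y)+\min_Sc\big)\Big\}.$$
Let $b$ be the average given by Lemma 5 for $V$. Round $\bar y=(y+b)/2$ to $y'$. Replace $x$ by $\mathrm{Step}(x,y')$ and $y$ by $y'$. This takes constant time.

We verify (6). The set $S$ is a $\frac1{16\kappa}$-sketch at $y$, so there are $s^*\in S$ and $\mu>0$ with $\|p^*-\mu s^*\|_y\le\frac14$. Applying (2) to $e$ and $h$, and using the triangle inequality, gives
$$\tfrac34\le\mu\le\tfrac54,\qquad h(s^*)\le\tfrac13h(y),\qquad\|s^*\|_y\le8\kappa. \tag{7}$$

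In terms of $h$, the second threshold defining $V$ lies between $\frac12h(y)$ and $\frac23h(y)$. By (7) and Lemma 7, $s^*\in V$. Consequently
$$s^*\preceq\kappa b,\qquad b\preceq16\kappa y,\qquad h(b)\le\tfrac23h(y).$$
Rounding gives $\frac{15}{16}\bar y\preceq y'\preceq\frac{17}{16}\bar y$. It follows that
$$h(y')\le\tfrac{17}{16}\cdot\tfrac56h(y)\le0.9\,h(y),$$
$$p^*\preceq\tfrac54\kappa b+\tfrac14y\preceq4\kappa y',$$
$$\tfrac14y\preceq y'\preceq16\kappa y.$$
The last line gives $y'\in Q_{2k+2}$ and $\rho(y,y')\le2D+4$. So Step succeeds, and (6) is preserved.

We have $h(o)\le2^{O(L)}$, and every nonzero value of $h$ on $P$ is at least $2^{-O(L)}$. After $J/2$ iterations, (7) therefore forces $h(s^*)=0$. The best point of the current sketch is an exact minimizer. ∎

## 6. Enumerating the faces

**Proof of Theorem 1.** We use gift wrapping [10] on flags. Set $G_{-1}=\emptyset$ and $G_d=Q$. For each flag and each $0\le i<d$, exactly one other flag differs from it only in $G_i$. The resulting graph on the flags is connected, and we traverse it.

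A first flag can be found in $O(n)$ time. Rotate a supporting hyperplane at most $d$ times until it supports a facet, keep the points on that facet, and recurse.

Represent a flag by input points $p_0,\dots,p_d$ such that $p_0,\dots,p_l$ lie in and span $G_l$ for each $l$. Let $g_0,\dots,g_d$ be the dual basis of linear functions. Then $g_l$ is nonnegative on $G_l$, and its zero set there is $G_{l-1}$. Hence $G_{i+1}$ is the set of lexicographic minimizers of $(g_d,\dots,g_{i+2})$ over $Q$.

The map $(g_i,g_{i+1})$ takes the cone over $G_{i+1}$ to its quotient by the span of $G_{i-1}$. This is a pointed planar cone. Its two boundary rays correspond to $G_i$ and to the replacement face $G_i'$. So we need a point $p'$ attaining
$$\tau^*=\min\left\{\frac{g_i(p)}{g_{i+1}(p)}:\ p\in P\cap G_{i+1},\ g_{i+1}(p)>0\right\}.$$
The new flag is then represented by $(p_0,\dots,p_{i-1},p',p_i,p_{i+2},\dots,p_d)$.

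We have $\tau>\tau^*$ exactly when $g_i-\tau g_{i+1}$ has a negative minimum on $P\cap G_{i+1}$. This is decided by lexicographically minimizing
$$(g_d,\dots,g_{i+2},\ g_i-\tau g_{i+1})$$
over $P$. For an $O(L)$-bit value $\tau$, this is a single $O(L)$-bit extreme-point query: combine the functions with weights that are powers of a sufficiently large number $2^{O(L)}$.

The ratios have magnitude at most $2^{O(L)}$, and distinct ratios differ by at least $2^{-O(L)}$. Binary search with $O(L)$ queries therefore finds a $\tau>\tau^*$ below every larger ratio. The query at this $\tau$ returns a suitable $p'$.

Each neighboring flag thus costs $O(L^2)$ time. Identify each face by the reduced row echelon form of its span, and keep the visited faces and flags in search trees. An operation costs $O(\log F)=O(L)$. The traversal takes $O(FL^2)$ time and reveals every face and every cover relation of the face lattice. Adding the preprocessing time proves the theorem. ∎

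**Proof of Corollary 3.** For (a), find an $O(L)$-bit interior point by linear-time linear programming in fixed dimension. Then apply polarity, which preserves the number of flags.

For (b), lift a site $p$ of weight $\omega$ to $(p,|p|^2-\omega)$. Add one point at a sufficiently large height $2^{O(L)}$ above an interior point of the hull of the sites. The resulting polytope consists of the lower hull and a cone over its boundary, so it has $O(f)$ flags. The lower hull is dual to the diagram.

The nearest site to $q$ minimizes $(p,t)\mapsto t-2\langle q,p\rangle$, and the added point never does. Apply Theorems 1 and 2 in dimension $d+1$. ∎

## 7. Delaunay triangulations of real points

This section proves Theorem 4 and is independent of Sections 2–6. Distances are now Euclidean. Note that $f\ge n$.

Miller and Sheehy [16] add Steiner points and remove them all by one sequence of flips. We use their flipping procedure, but remove the Steiner points in $O(\log n)$ batches. During each batch, every Delaunay face of the input interacts with only $O(1)$ Steiner points in expectation. The Steiner sets are linear-size meshes in the spirit of [6, 15, 17].

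### A hierarchy of Steiner sets

Let $\Lambda=2400d$. Consider a pair of points $y,y'$ and a grid point $z\in2^k\mathbb Z^d$, where $k\in\mathbb Z$.

- The pair *requires* $z$ if $|y-y'|\ge2^k$ and both points are within $\Lambda2^k$ of $z$.
- The pair *allows* $z$ if $|y-y'|\ge2^{k-1}$ and both points are within $2\Lambda2^k$ of $z$.

For a set $Y$, a well-separated pair decomposition [7] gives $O(|Y|)$ representative pairs in $O(|Y|\log|Y|)$ time. Every pair $y,y'$ has a representative whose endpoints are within $|y-y'|/4$ of $y$ and $y'$, respectively.

Let $N(Y)$ consist of the grid points allowed by the representatives. It contains every point required by a pair of $Y$. Moreover, all pairs of $Y$ together allow only $O(|Y|)$ points. Indeed, each such point lies within $O(r)$ of a representative pair of some length $r$, on a grid of spacing $\Theta(r)$.

Let $Y_0=P$ and $\ell=\lceil\log n\rceil$. For $0\le i<\ell$, form $Y_{i+1}$ by keeping each point of $Y_i$ independently with probability $1/2$. Define
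$$N_i=\bigcup_{k=i}^{\ell}N(Y_k)\quad(0\le i\le\ell),\qquad N_{\ell+1}=\emptyset,\qquad N_{-1}=N_0\cup P.$$
Let $X$ consist of $P$ and all points allowed by pairs of $P$. This set is not random, has size $O(n)$, and contains every $N_i$.

In what follows, balls are closed and include halfspaces. A ball is *$N$-empty* if its interior misses $N$. Let $U_i(x)$ be the union of all $N_{i+1}$-empty balls that meet an $N_{i+1}$-empty ball containing $x$. Put
$$\gamma_i(x)=1+|N_i\cap U_i(x)|.$$

**Lemma 10.** For every fixed $x$ and every $-1\le i\le\ell$, we have $\mathbb E[\gamma_i(x)^{d+2}]=O(1)$.

*Proof.* For $i=\ell$, use $|N_\ell|=O(|Y_\ell|)$, where $|Y_\ell|$ is binomial with mean at most $1$.

Otherwise set $Y_{-1}=P$, condition on $Y_i$, and write $Y=Y_{i+1}$. The set $Y$ is empty with probability at most $2^{-|Y_i|}$, and always $|N_i|=O(|Y_i|)$. That event contributes $O(1)$, so assume $Y\ne\emptyset$.

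*A grid observation.* If $y,y'\in Y$ are at distance $r>0$, then
$$\text{every $N_{i+1}$-empty ball meeting $B(y,10r)$ has diameter at most }r/20. \tag{8}$$
To prove this, choose $k$ with $r/(200d)<2^k\le r/(100d)$. Every point of $2^k\mathbb Z^d\cap B(y,11r)$ is required. A ball violating (8) contains a ball of diameter $r/20$ inside $B(y,11r)$, and so has such a grid point in its interior.

*Confining $U_i(x)$.* Let $y$ be the point of $Y$ nearest to $x$, with ties broken in a fixed order, and let $t=|x-y|$. Among the distances from $y$ to points of $Y$, let $a\ge0$ be the largest that is at most $t/5$. Let $b$ be the smallest that exceeds $t/5$, or $\infty$ if there is none.

By (8), $U_i(x)\subseteq B(x,b/10)$. If $a>0$, then (8) also shows that $U_i(x)$ misses $B(y,2a)$, because $t\ge5a$.

If $b\le2t$, let $\Omega$ be the open ball of radius $t$ about $x$. Otherwise let $\Omega$ be the shell $\{v:a<|v-y|<b\}$. In both cases $\Omega$ misses $Y$. If $b'$ denotes its outer radius, then $U_i(x)$ lies within $0.6\,b'$ of its center.

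*Counting.* Let $m=|Y_i\cap\Omega|$. A Steiner point $z\in N_i\cap U_i(x)$ is allowed by a pair $y_1,y_2\in Y_i$ at some scale $2^k$. There are three cases.

1. Both points lie in $\Omega$. Such pairs allow $O(m)$ points in total.
2. One point is at distance at least $b'$ from the center. Then $2\Lambda2^k\ge0.4\,b'$. The grids are nested, so there are $O(1)$ such points $z$ within $b'$ of the center.
3. Otherwise $\Omega$ is a shell, one point, say $y_1$, lies in $B(y,a)$, and $y_2\in B(y,a)\cup\Omega$. Put $r=\max(a,|y-y_2|)$. Since $a\le|z-y_1|\le2\Lambda2^k$, we get $r/(6\Lambda)\le2^k\le4r$ and $|z-y|=O(r)$. There are at most $m+1$ values of $r$, and each gives $O(1)$ points.

For $i=-1$, the only input point that can lie in $U_i(x)$ is $y$. In all cases, then, $\gamma_i(x)=O(m+1)$.

*The size of $m$.* For $i=-1$ we have $m=0$. For $i\ge0$, expose the sampling coins in order of distance from $x$ until $y$ is found. The number of failures has a geometric tail, and it bounds $m$ when $\Omega$ is a ball.

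Next order the unexposed points by distance from $y$. Starting at radius $t/5$, expose them inward and outward until a sampled point is met in each direction. These two runs of failures also have geometric tails. The three runs together contain all points of $Y_i$ in the shell. Hence every fixed moment of $m$ is bounded. ∎

### The algorithm

After constructing the Steiner sets, we perturb all coordinates symbolically to remove degeneracies and ties. Each test involves $O(1)$ points and still takes constant time. The perturbation does not change the Delaunay triangulation of $P$, which is in general position. Lemma 10 is also unaffected, since its geometric estimates have slack.

**Insertion.** Build the Delaunay triangulation of $P\cup N_0$ by inserting the batches $N_i\setminus N_{i+1}$ for $i=\ell,\dots,-1$. Use the standard conflict-graph algorithm [11], treating hull facets as simplices whose balls are halfspaces.

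The work consists of creating simplices and testing uninserted points against them. A point $x$ is tested against a new simplex $\sigma$ only if it lies in the ball of one of the two old simplices at the horizon facet of $\sigma$.

During batch $i$, all these balls are $N_{i+1}$-empty. The vertices of $\sigma$ therefore lie in $N_i\cap U_i(x)$. The same is true if $x$ is the point whose insertion creates $\sigma$. So the batch performs
$$O\Big(\sum_{x\in X}\gamma_i(x)^{d+1}\Big)$$
creations and tests. By Lemma 10, this is $O(n)$ in expectation. Even with a logarithmic cost per operation, all insertions take expected time $O(n\log^2n)$.

**Removal.** For $i=0,\dots,\ell$, we pass from the Delaunay triangulation of $P\cup N_i$ to that of $P\cup N_{i+1}$. Let $Z=N_i\setminus N_{i+1}$. Lift each site $v$ to height $|v|^2$, add $\tau$ to the heights of the sites in $Z$, and increase $\tau$ from $0$ to $\infty$.

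Maintain the lower hull as in [16]. A heap stores the times at which adjacent simplices become coplanar. Each event is a bistellar flip on $d+2$ sites and costs $O(\log n)$.

No other events occur. A site outside $Z$ always stays on the lower hull. A site of $Z$ that leaves it never returns, because no site rises faster.

For large $\tau$, the full-dimensional simplices with no vertex in $Z$ are exactly the Delaunay simplices of $P\cup N_{i+1}$. We finish the round by discarding the others.

To bound the work, call a nonempty set of at most $d+2$ sites *tight* if, for some $\tau\ge0$, its lifts lie on a lower supporting hyperplane. Every simplex that occurs is tight, and so is the set of sites in each flip. A given set flips at most once, because its coplanarity determinant is affine in $\tau$.

The hyperplane of a tight set $\sigma$ defines a $(P\cup N_{i+1})$-empty ball containing $\sigma$. Thus $\sigma\cap P$ is empty or is a face of the Delaunay triangulation of $P$. Also, for every $v\in\sigma$,
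$$\sigma\setminus P\subseteq N_i\cap U_i(v).$$

Fix one vertex $v_\varphi$ of each Delaunay face $\varphi$ of $P$. The number of tight sets in round $i$ is at most
$$\sum_\varphi\gamma_i(v_\varphi)^{d+2}+\sum_{x\in X}\gamma_i(x)^{d+2}.$$
By Lemma 10, its expectation is $O(f+n)=O(f)$. Each of the $O(\log n)$ rounds therefore takes expected time $O(f\log n)$. Since $N_{\ell+1}$ is empty, the last round outputs the Delaunay triangulation of $P$. This proves Theorem 4. ∎
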